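\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\fr}{\mathfrak{f}}

\begin{document}
\title[Intrinsic characterizations of h-extendibility]{Intrinsic characterizations of h-extendibility on pseudoconvex domains of finite type in $\mathbb{C}^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32F45, 32T25, 32Q05}
\keywords{Invariant metrics, Finite type, h-extendibility, Scaling, Holomorphic sectional curvature}

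\begin{abstract}
We determine, in every dimension, the smoothly bounded pseudoconvex domains of finite type on which the Kobayashi metric is comparable to the Carath\'eodory metric. They are the domains all of whose finite type scaling limits are h-extendible. The same condition is equivalent to the comparability of the Kobayashi and Bergman metrics, to the convergence of the scaling method along every sequence, and to the existence of a complete K\"ahler metric with pinched negative holomorphic sectional, or bisectional, curvature. In particular, every boundary point of a uniformly squeezing domain of finite type is h-extendible.
\end{abstract}

\maketitle

\section{Introduction}
A bounded domain in $\CC^n$ carries several biholomorphically invariant metrics and volume elements, and a basic problem is to read the geometry of the boundary from the way they compare. Near a strongly pseudoconvex boundary they are asymptotic to those of the ball. Liu, Pu and Wang \cite{LPW} showed that this characterizes strong pseudoconvexity among domains of finite type in $\CC^2$, whether it is measured by the squeezing function, by volume elements, by invariant metrics or by holomorphic sectional curvature. For the squeezing function, Qin \cite{Qin} has since obtained the characterization in all dimensions.

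On weakly pseudoconvex domains one asks instead for uniform bounds. The classical results are the following \cite{Cat89,He93,Fra}.

\begin{thm}\label{known}
Let $\Omega\subset\CC^n$ be a smoothly bounded pseudoconvex domain of finite type. If $n=2$, or the Levi form has corank at most one, or $\Omega$ is convex, then the Carath\'eodory, Bergman and Kobayashi metrics $C_\Omega,B_\Omega,K_\Omega$ are bi-Lipschitz equivalent.
\end{thm}

Finite type alone does not give such bounds. Forn\ae ss and Rong \cite{FR} found domains of finite type in $\CC^3$ whose squeezing function $s_\Omega$ has infimum zero, and Edigarian \cite{Ed} gave a real-analytic domain on which $C_\Omega$ and $K_\Omega$ are not comparable. Bracci, Gaussier and Zimmer \cite{BGZ} conjectured that finite type is equivalent to the existence of a complete K\"ahler metric with pinched negative bisectional curvature near the boundary, but the domains of \cite{FR} carry no such metric; see \cite{BG,Bak}. These results provide sufficient conditions on one side and examples on the other. We give a condition that is necessary and sufficient.

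Recall that a boundary point is \emph{h-extendible}, or semiregular, if its weighted homogeneous model is of finite type \cite{Yu,DH}; see Section \ref{sec:hext}.

\begin{defn}\label{def:limit}
Let $\rho_\infty$ be smooth near $0$, with $\rho_\infty(0)=0$ and $d\rho_\infty(0)\ne0$. The germ of $\{\rho_\infty=0\}$ at $0$ is a \emph{scaling limit} of $\partial\Omega$ if there are automorphisms $\Psi_j$ of $\CC^n$, a neighbourhood $W$ of $0$ and functions $\rho_j\to\rho_\infty$ in $C^\infty(W)$ with $\Psi_j^{-1}(\Omega)\cap W=\{\rho_j<0\}$. We call $\Omega$ \emph{stably h-extendible} if every scaling limit of finite type is h-extendible.
\end{defn}

The germs of $\partial\Omega$ are themselves scaling limits. The next definition says that Pinchuk's scaling method always converges.

\begin{defn}\label{def:scal}
A domain $\Omega$ with smooth defining function $\rho$ is \emph{scalable} if the following holds whenever $p_j\to p$ in $\partial\Omega$, $t_j\to0^+$ and $d\rho_p(\nu)>0$. Along a subsequence, there are polynomial automorphisms $\Psi_j$ of $\CC^n$ with
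\[
\Psi_j(0)=p_j,\qquad \partial\Psi_j/\partial z_1\equiv t_j\nu,\qquad \Psi_j\to p\ \text{ locally uniformly},
\]
such that $t_j^{-1}\rho\circ\Psi_j$ converges in $C^\infty_{\rm loc}(\CC^n)$ to a polynomial $\re(\beta z_1)+P(z_2,\dots,z_n)$ whose zero set is of finite type.
\end{defn}

Our main theorem is as follows. The invariants in it are defined in Section \ref{sec:inv}.

\begin{thm}\label{main}
For a smoothly bounded pseudoconvex domain $\Omega\subset\CC^n$ of finite type, $n\ge2$, the conditions below are equivalent.

(1) $\Omega$ is stably h-extendible.

(2) $\Omega$ is scalable.

(3) The Fridman invariant satisfies $\inf_\Omega\fr_\Omega>0$.

(4) The Carath\'eodory and Kobayashi--Eisenman volume elements satisfy $\inf_\Omega M^C_\Omega/M^K_\Omega>0$.

(5) $C_\Omega$ and $K_\Omega$ are bi-Lipschitz equivalent.

(6) $B_\Omega$ and $K_\Omega$ are bi-Lipschitz equivalent.

(7) $\Omega$ has a complete K\"ahler metric with pinched negative holomorphic sectional curvature outside a compact set.

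(8) $\Omega$ has a complete K\"ahler metric with pinched negative holomorphic bisectional curvature everywhere.

\noindent All of them hold if $\inf_\Omega s_\Omega>0$.
\end{thm}

For the domains of Theorem \ref{known}, scaling sequences are built from the special form of the boundary, as in \cite{BP,Gau}. The main point here is the reverse direction: any one of the intrinsic bounds (3)--(7) forces such sequences to exist, and hence implies all the other bounds. We do not decide whether (1)--(8) imply $\inf_\Omega s_\Omega>0$.

There is also a statement at a single point, which contains the obstruction of \cite{FR}.

\begin{thm}\label{point}
Let $\Omega\subset\CC^n$ be a bounded domain whose boundary is smooth, pseudoconvex and of finite type near $p$, and let $\nu$ be the outer normal at $p$. Then $p$ is h-extendible if and only if
\[
\liminf_{t\to0^+}\fr_\Omega(p-t\nu)>0.
\]
Moreover, $p$ is h-extendible if $s_\Omega$ or $M^C_\Omega/M^K_\Omega$ has a positive lower limit along this normal.
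\end{thm}

The next result gives a sharp bound on the type in $\CC^3$. It also shows that the word ``stably'' cannot be dropped from Theorem \ref{main}.

\begin{cor}\label{cor}
Conditions (1)--(8) hold on every smoothly bounded pseudoconvex domain in $\CC^3$ of type at most $4$. They all fail on
\[
\Omega=\{z\in\CC^3:\re z_1+|z_1z_2z_3|^2+|z_2|^6+|z_3|^6+|z|^8<0\},
\]
although this bounded real-analytic domain is strongly pseudoconvex except at one point, which is h-extendible of type $6$.
\end{cor}

Section \ref{sec2} contains preliminaries, and shows that each of (3)--(7) yields maps from the ball through which all other such maps factor. In Section \ref{sec3} we show that these maps have well-defined growth exponents along a normal, and that the exponents are the weights of a model of finite type. We then obtain scaling sequences by a descent on the multitype. The descent is modelled on resolution of singularities by weighted blow-ups \cite{ATW,McQ}. Section \ref{sec4} constructs holomorphic functions and K\"ahler metrics on scalable domains, and Section \ref{sec5} completes the proofs.

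\section{Preliminaries}\label{sec2}
\subsection{Notations}
(1) $B_r\subset\CC^n$ is the ball of radius $r$ about $0$, $\BB=B_1$, $\Delta$ is the unit disc, and $e=(1,0,\dots,0)$.

(2) $\delta=\delta_\Omega$ is the Euclidean distance to $\partial\Omega$. The symbols $\lesssim$ and $\approx$ denote inequalities up to uniform positive constants.

(3) A \emph{curve} is a nonconstant holomorphic germ $(\CC,0)\to\CC^n$. We abbreviate plurisubharmonic to psh.

(4) A defining function is \emph{normalized} if $\rho(z+\tau e)=\rho(z)+\tau$ for real $\tau$. After a linear change of coordinates, the implicit function theorem lets us assume that $\rho_j$ and $\rho_\infty$ in Definition \ref{def:limit} are normalized. Definition \ref{def:scal} does not depend on the defining function used near $p$, because $\Psi_j\to p$.

\subsection{The Intrinsic Invariants}\label{sec:inv}
All maps in the following definitions are holomorphic:
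\begin{align*}
K_\Omega(z,X)&=\inf\{|\xi|: h:\Delta\to\Omega,\ h(0)=z,\ \xi h'(0)=X\},\\
C_\Omega(z,X)&=\sup\{|f'(z)X|: f:\Omega\to\Delta\},\\
M^K_\Omega(z)&=\inf\{|\det\phi'(0)|^{-2}:\phi:\BB\to\Omega,\ \phi(0)=z\},\\
M^C_\Omega(z)&=\sup\{|\det F'(z)|^2:F:\Omega\to\BB,\ F(z)=0\}.
\end{align*}
The Bergman metric has potential $\log\kappa_\Omega$, where $\kappa_\Omega(z)=\sup\{|f(z)|^2:\|f\|_{L^2}\le1\}$, and
\[
B_\Omega(z,X)=\kappa_\Omega(z)^{-1/2}\sup\{|f'(z)X|:f(z)=0,\ \|f\|_{L^2}\le1\}.
\]
The squeezing function $s_\Omega(z)$ is the supremum of all $r$ such that $B_r\subset F(\Omega)$ for an injective $F:\Omega\to\BB$ with $F(z)=0$. The Fridman invariant $\fr_\Omega(z)$ is the supremum of $\tanh r$ over all $r$ such that the Kobayashi ball of radius $r$ about $z$ lies in the image of an injective $\phi:\BB\to\Omega$. One has $s_\Omega\le\fr_\Omega$ \cite{NV}. A curvature is \emph{pinched negative} if it lies between two negative constants.

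\subsection{Finite Type and h-Extendibility}\label{sec:hext}
Type always means D'Angelo type. A real-analytic hypersurface is of finite type at a point exactly when it contains no curve through that point \cite{DA}. We use the following consequence of Catlin's work \cite{Cat87}.

\begin{thm}[\cite{Cho}; see also \cite{Sib87}]\label{cho}
Let $D$ be a bounded domain whose boundary is smooth, pseudoconvex and of finite type near $p$. There are a neighbourhood $W$ of $p$ and $\epsilon>0$ such that $K_D(z,X)\gtrsim|X|\delta_D(z)^{-\epsilon}$ on $D\cap W$. There is also a continuous function $\psi$ on $\overline D\cap W$, psh on $D\cap W$, with $\psi(p)=0$ and $\psi<0$ elsewhere.
\end{thm}

Given $m=(m_1,\dots,m_n)$ with $1\le m_1\le\dots\le m_n$, assign the weight $1/m_i$ to $z_i$ and $\bar z_i$, and put
\[
D_tz=(t^{1/m_1}z_1,\dots,t^{1/m_n}z_n).
\]
Let $\ord u$ be the least weight of a monomial in the Taylor series of $u$ at $0$. A pseudoconvex germ $\{\rho=0\}$ is h-extendible if, for some $m$ and in some holomorphic coordinates,
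\begin{equation}\label{hext}
\begin{gathered}
\ord(\rho-\rho_0)>1,\quad\text{where $\rho_0$ is a homogeneous polynomial of weight $1$,}\\
\text{and $\{\rho_0=0\}$ contains no curve through $0$.}
\end{gathered}
\end{equation}
In this case $\rho_0$ does not vanish identically on any coordinate axis, so the $m_i$ are integers. Since $d\rho(0)\neq0$ we have $m_1=1$. Also $m_2>1$, since a real linear function on $\CC^2$ vanishes on a complex line.

\begin{lemma}\label{coord}
(1) If $y$ is another coordinate system with $\ord y_i\ge1/m_i$, then $y$ and $m$ define the same order function, and \eqref{hext} holds in $y$ if it holds in $z$.

(2) Assume \eqref{hext}. If $g$ is a holomorphic germ fixing $0$ and $\ord(\rho\circ g)\ge1$, then $\ord g_i\ge1/m_i$ for all $i$.

(3) If $\rho$ is normalized and h-extendible at $0$, there is a polynomial automorphism $\Theta$ with $\Theta(0)=0$ and $\partial\Theta/\partial z_1\equiv e$ such that $\rho\circ\Theta$ satisfies \eqref{hext}.
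\end{lemma}

\begin{proof}
(1) The ideal of holomorphic germs of order at least $\mu$ in $y$ is contained in the corresponding ideal for $z$. They have the same finite codimension, so they coincide. Hence the two orders agree, and the leading parts of $y$ and $y^{-1}$ are mutually inverse polynomial maps. These carry one $\rho_0$ to the other.

(2) Let $\kappa=\min_i m_i\ord g_i$, which we may assume finite, and let $g_i^0$ be the part of $g_i$ of weight $\kappa/m_i$. The part of $\rho\circ g$ of weight $\kappa$ is $\rho_0\circ g^0$. It is nonzero because $g^0$ is nonconstant. So $\kappa\ge1$.

(3) Let \eqref{hext} hold in coordinates $y$, and put $S_i=\{y_1=\dots=y_i=0\}$. As $\partial\rho(0)$ is a multiple of $dy_1(0)$, the vector $e$ is transverse to $S_1$. After a linear change of $z_2,\dots,z_n$, the functions $z_{i+1},\dots,z_n$ are coordinates on $S_i$ for every $i$. Write $z_i=r_i(z_{i+1},\dots,z_n)$ on $S_i$. Then $z_i-r_i$ lies in the ideal $(y_1,\dots,y_i)$, so it has order at least $1/m_i$ in $y$. This remains true after truncating $r_i$ at degree $m_n$. By (1), the inverse of the triangular map $(z_i-r_i)_i$ is as required.
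\end{proof}

The proof of (2) allows any weights on the source of $g$. It follows that $m$ is Catlin's multitype, so \eqref{hext} agrees with the definition in \cite{Yu,DH}.

\subsection{Universal Maps}
\begin{defn}
A holomorphic map $\phi:\BB\to\Omega$ is \emph{$c$-universal at} $a=\phi(0)$ if every holomorphic $h:\BB\to\Omega$ with $h(0)=a$ can be written on $B_c$ as $\phi\circ\tilde h$, with $\tilde h:B_c\to\BB$ holomorphic and $\tilde h(0)=0$.
\end{defn}

\begin{lemma}\label{lift}
If $0<c\le1$ and $K_\Omega(\phi(\zeta),\phi'(\zeta)X)\ge c|X|$ for all $\zeta\in\BB$ and $X\in\CC^n$, then $\phi$ is $c/4$-universal.
\end{lemma}

\begin{proof}
The map $\phi$ is locally biholomorphic, so $\tilde h=\phi^{-1}\circ h$ is defined near $0$. Suppose it is defined on $B_r$, with $r\le c/4$. There $c|\tilde h'X|\le K_\Omega(h,h'X)\le2|X|$. Thus $\tilde h$ extends continuously to $\overline B_r$ with values in $\overline B_{1/2}$, and then holomorphically to a larger ball.
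\end{proof}

\begin{proposition}\label{univ}
(1) If $\fr_\Omega(a)\ge\epsilon$ or $M^C_\Omega(a)\ge\epsilon M^K_\Omega(a)$, then there is a $c$-universal map at $a$, with $c=c(\epsilon,n)>0$.

(2) If $\Omega$ satisfies (5), (6) or (7) of Theorem \ref{main}, then for some $c>0$ there is a $c$-universal map at every point.
\end{proposition}

\begin{proof}
(1) The first case follows from the distance decreasing property. In the second, there are $\phi:\BB\to\Omega$ and $F:\Omega\to\BB$ with $\phi(0)=a$ and $|\det(F\circ\phi)'(0)|^2\ge\epsilon/2$. By the Cauchy estimates, on a ball of fixed radius we have $|X|\lesssim|(F\circ\phi)'X|\le K_\Omega(\phi,\phi'X)$. Apply Lemma \ref{lift}.

(2) Suppose first that $g$ is a complete K\"ahler metric with bounded holomorphic sectional curvature and $g\lesssim K_\Omega^2$. Its curvature tensor is bounded. By Shi's theorem \cite[Theorem 7.1]{BGZ}, $g$ is bi-Lipschitz to a complete K\"ahler metric for which each covariant derivative of the curvature is bounded. By \cite[Theorem 9]{WY}, there are then holomorphic maps $\phi:\BB\to\Omega$, with arbitrary centre, such that $\phi^*g$ is uniformly comparable to the Euclidean metric. Lemma \ref{lift} applies to them.

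\emph{Assume (7).} We only need $g\lesssim K_\Omega^2$. Let $h$ be a disc in $\Omega$, holomorphic near $\overline\Delta$, and let $(1-|\zeta|^2)^2g(h',h')$ attain its maximum at $\zeta_0$. If $h(\zeta_0)$ lies in the exceptional compact set, the maximum is uniformly bounded by the Cauchy estimates. Otherwise it is uniformly bounded by the proof of the Ahlfors--Schwarz lemma.

\emph{Assume (6).} The Bergman metric is complete \cite{Oh}. It is induced by a Fubini--Study metric, so its holomorphic sectional curvature is bounded above. We need a lower bound. In any direction at any point there is a disc $h$ such that $\lambda=B_\Omega(h,h')^2$ satisfies $\lambda(0)\gtrsim1$, and $\lambda\lesssim1$ on $\frac12\Delta$. Write $\kappa_\Omega\circ h=\|E\|^2$, with $E$ holomorphic and Hilbert space valued. The Laplacian of $\log\|E\|^2$ is $4\lambda$, so on $\frac12\Delta$ this function is harmonic up to a bounded term. After multiplying $E$ by a zero-free holomorphic function, $\|E\|\approx1$ there. Hence the derivatives of $\lambda$ at $0$ are bounded, and so is the Gauss curvature of $\lambda|d\zeta|^2$ at $0$. This curvature is at most the holomorphic sectional curvature in the direction $h'(0)$.

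\emph{Assume (5)}, say $K_\Omega\le AC_\Omega$. Below, $f$ ranges over the closed unit ball of $H^\infty(\Omega)$. Choose $f_1,\dots,f_n$ in this ball so that their Jacobian at $a$ has maximal modulus, and put $F=(f_i-f_i(a))_i$. Let $\phi:B_R\to\Omega$ be the inverse branch of $F$ with $\phi(0)=a$, with $R$ maximal. Put
\[
M(\zeta)=\sup_f\|(f\circ\phi)'(\zeta)\|\ge1.
\]
Cramer's rule gives $M(0)\le\sqrt n$. For a unit vector $Y$ there is a disc $h$ with $h(0)=\phi(\zeta)$ and $(F\circ h)'(0)=Y/(2AM(\zeta))$. Differentiate $f\circ h=(f\circ\phi)\circ(F\circ h)$ twice at $0$ and use the Cauchy estimates. This gives $\|(f\circ\phi)''\|\lesssim M^3$, so $|\nabla M|\lesssim M^3$. Hence $M\le2\sqrt n$ on $B_{\min(R,r_0)}$ for some $r_0=r_0(A,n)>0$.

Suppose $R<r_0$. Then $\phi'$ is bounded, and $\phi$ extends continuously to $\overline B_R$. Let $|\zeta_0|=R$. For a fixed $c>0$ there are discs $h_k$ with $h_k(0)=\phi((1-1/k)\zeta_0)$ and $(F\circ h_k)'(0)=-c\zeta_0/R$. For a fixed small $t_0$ and all large $k$, we have $|F(h_k(t))|<R-ct/2$ on $[0,t_0]$. By analytic continuation $h_k(t_0)=\phi(F(h_k(t_0)))$, and this point stays in a compact subset of $\Omega$. As $\Omega$ is taut \cite{KR}, it follows that $\phi(\zeta_0)\in\Omega$. The matrix $F'$ is invertible there, since $\phi'$ is bounded. So $\phi$ extends beyond $\overline B_R$, a contradiction. Thus $R\ge r_0$. Since $F$ is bounded and $F\circ\phi=\mathrm{id}$, Lemma \ref{lift} applies to $\phi(r_0\,\cdot)$.
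\end{proof}

\section{Scaling limits of finite type}\label{sec3}
In Sections \ref{sec:loc} and \ref{sec:exp} we fix a scaling limit $\{\rho=0\}$ that is pseudoconvex and of finite type at $0$. We write $\Omega_j=\Psi_j^{-1}(\Omega)$, and assume that $\rho_j$ and $\rho=\rho_\infty$ are normalized.

\subsection{Localization}\label{sec:loc}
The following lemma adapts arguments of Sibony \cite{Sib81} and Berteloot \cite{Ber}.

\begin{lemma}\label{attr}
For every small $r>0$ and every $\eta\in(0,1)$ there is $r'>0$, depending only on $\rho,W,r,\eta$, such that the following hold for large $j$.

(1) There is a continuous psh function $b:\Omega_j\to[0,1]$ such that $b=0$ outside $B_r$, $b\ge1-\eta$ on $\Omega_j\cap B_{r'}$, and $b-\eta|z|^2/2$ is psh on $\{b>0\}$.

(2) If $h$ maps $\Delta$ or $\BB$ holomorphically to $\Omega_j$ and $|h(0)|<r'$, then $|h(\zeta)|<r$ for $|\zeta|\le1/2$. In particular $K_{\Omega_j}(z,X)\ge|X|/(2r)$ on $\Omega_j\cap B_{r'}$.
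\end{lemma}

\begin{proof}
(1) Let $\psi$ be the peak function of Theorem \ref{cho} for $\{\rho<0\}$, multiplied by a constant so that $\psi\le-2$ for $r/2\le|z|\le2r$. Choose $r'<r/4$ so that $\psi\ge-\eta/2$ for $|z|<2r'$. For large $j$ put
\[
b(z)=\max\{0,\ 1-\eta/2+\eta|z|^2/2+\psi(z-r'e)\}
\]
on $\Omega_j\cap B_r$, and extend $b$ by zero.

(2) It suffices to treat discs. Apply (1) with a fixed radius and $\eta=1/2$, obtaining $b$ and an inner radius $r_1$. Let $\chi$ be a cut-off function supported in $B_{r_1/2}$ and equal to $1$ near $0$. For a fixed large $C$ and any $x\in\Omega_j\cap B_{r_1/2}$, the function $u=\chi(z-x)\log|z-x|+Cb$ is psh and at most $C$. If $h(0)=x$, the maximum principle for $u\circ h-\log|\zeta|$ gives $|h'(0)|\le\exp C$. So any disc $h$ satisfies $|h'(\zeta)|\le4\exp C$ whenever $|\zeta|\le3/4$ and $|h(\zeta)|<r_1/2$.

Now let $r<r_1/4$, and suppose $|h(\zeta_0)|=r$ with $|\zeta_0|\le1/2$. Then $|h|>r/2$ on the disc of radius $\varrho=r\exp(-C)/8$ about $\zeta_0$. Take $b$ and $r'$ from (1) for the parameters $r/2$ and $\varrho^2/2$. The mean value inequality gives $b(h(0))\le1-\varrho^2$, so $|h(0)|\ge r'$.
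\end{proof}

\subsection{Growth Exponents}\label{sec:exp}
The aim of this subsection is the following result.

\begin{proposition}\label{key}
Suppose there is $c_0>0$ such that, for each small $s>0$ and all large $j$, the domain $\Omega_j$ has a $c_0$-universal map at $-se$. Then $\{\rho=0\}$ is h-extendible at $0$.
\end{proposition}

We assume this hypothesis in the next two lemmas. Let $D$ be the intersection of $\{\rho<0\}$ with a small ball about $0$. It is pseudoconvex, so $-\log\delta_D$ is psh. Fix $r$ so small that on $D\cap B_r$ we have $\delta_D\approx|\rho|$ and the estimate of Theorem \ref{cho}.

\begin{lemma}\label{phis}
There are $c>0$, an integer $L$ and, for small $s>0$, holomorphic maps $\phi_s:\BB\to\CC^n$ with $\phi_s(0)=0$ such that:

(1) $\rho\circ\phi_s\le s$ and $|\phi_s|\le s^{1/L}$.

(2) Every holomorphic $h:\BB\to B_r$ with $h(0)=0$ and $\rho\circ h<s$ equals $\phi_s\circ\tilde h$ on $B_c$, for some holomorphic $\tilde h:B_c\to\BB$ with $\tilde h(0)=0$.
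\end{lemma}

\begin{proof}
Fix a small $s$. By Lemma \ref{attr}, the universal maps at $-se$ send $B_{1/2}$ into $B_{r/2}$. Let $\phi$ be a subsequential limit on $B_{1/2}$, and put $\phi_s(\zeta)=\phi(\zeta/8)+se$. Then $\rho\circ\phi_s\le s$. Given $h$ as in (2), the map $h(\zeta/2)-se$ sends $\BB$ into $\Omega_j$ for large $j$. Its lifts satisfy $|\tilde h_j(\zeta)|\le|\zeta|/c_0$. Passing to a limit gives (2) with $c=c_0/16$.

The map $f=\phi-se$ sends $B_{1/2}$ into $D\cap B_r$. The function $u=\log(\delta_D\circ f/s)$ is superharmonic, with $u\ge-C$ and $u(0)\le C$. So it is bounded in $L^1(B_{1/4})$, uniformly in $s$. By Theorem \ref{cho}, the psh function $\log(s^{-\epsilon}\|f'\|)$ is at most $C+\epsilon u$ on $B_{1/4}$. It is therefore uniformly bounded above on $B_{1/8}$. Thus $|\phi_s|\lesssim s^\epsilon$, and any $L>1/\epsilon$ will do.
\end{proof}

For the rest of this subsection, $s$ tends to $0$ through the values $2^{-k}$. We need the deterministic form of Oseledets' theorem.

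\begin{thm}[{\cite[Proposition 1.3]{Ru}}]\label{osel}
Let $A_s$ be invertible linear maps of a finite-dimensional Hermitian space, with $\|A_{s/2}A_s^{-1}\|$ bounded. Suppose that $\log\|\wedge^lA_s\|/\log s$ has a finite limit for every $l$. Then $v(f)=\lim\log\|A_sf\|/\log s$ exists for each $f\ne0$. For any basis $(f_i)$ adapted to the flag of subspaces $\{v\ge\mu\}$, we have
\[
\sum_iv(f_i)=\lim\frac{\log|\det A_s|}{\log s}.
\]
\end{thm}

\begin{lemma}\label{expo}
There are holomorphic coordinates $y$ centred at $0$ and numbers $1\ge\mu_1\ge\dots\ge\mu_n\ge1/L$ such that each Taylor coefficient of $y_i\circ\phi_s$ has modulus at most $s^{\mu_i-o(1)}$, and
\[
|\det\phi_s'(0)|=s^{\mu_1+\dots+\mu_n+o(1)}.
\]
\end{lemma}

\begin{proof}
Let $J^N$ be the space of $N$-jets of holomorphic functions vanishing at $0$, with the monomials as an orthonormal basis. A map $h$ fixing $0$ acts on it by $h^*f=f\circ h$. Put $A_s=\phi_s^*$. In Lemma \ref{phis}(2) we have $h^*=\tilde h^*A_s$ and $\|\tilde h^*\|\le C_N$. Taking $h(\zeta)=c's\zeta$, with $c'$ small, shows that $A_s$ is invertible and $\|\phi_s'(0)^{-1}\|\lesssim1/s$. Taking $h=\phi_{s/2}$ shows that $\|A_{s/2}A_s^{-1}\|\le C_N$.

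\emph{Existence of the limits.} Fix $N$ and $l$, and let $T$ be the Taylor polynomial of $\rho$ of degree $L$. For $d\ge N$, let $M_d(s)$ be the supremum of $\|\wedge^lh^*\|$ over polynomial maps $h$ of degree at most $d$ such that
\[
h(0)=0,\qquad |h|^L\le s\ \text{ and }\ T\circ h\le s\ \text{ on }\BB.
\]
This is a positive semialgebraic function of the real variable $s$. Hence $M_d(s)\approx s^{\alpha_d}$ as $s\to0$, for some $\alpha_d$. A competitor for $M_d(s/2)$ satisfies $\rho\circ h<s$, so $M_d(s/2)\lesssim\|\wedge^lA_s\|$. Conversely, the Taylor polynomial of degree $d$ of $\phi_s(s^{1/d}\zeta)$ differs from this map by $o(s)$ on $\BB$, so it competes for $M_d(2s)$. Therefore
\[
s^{\alpha_d}\lesssim\|\wedge^lA_s\|\lesssim s^{\alpha_d-lN/d}.
\]
The upper and lower limits of $\log\|\wedge^lA_s\|/\log s$ thus differ by at most $lN/d$. As $d$ is arbitrary, Theorem \ref{osel} applies. Call its exponent $v_N$, and note that $v_{N+1}\le v_N$. The finite values of $v_1$ form a finite set $\Sigma\subset[1/L,1]$. Put $\Lambda=\lim\log|\det\phi_s'(0)|/\log s$.

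\emph{Choice of coordinates.} The subspace $J'\subset J^N$ of jets with zero differential is invariant under $A_s$. Choose a basis adapted to $v_N$ that consists of a basis $(w_k)$ of $J'$ and $n$ further elements $y_i$. Hadamard's inequality gives $|\det(A_s|_{J'})|\le s^{\sum v_N(w_k)-o(1)}$. Also $\det A_s=\det(A_s|_{J'})\det\phi_s'(0)$. Theorem \ref{osel}, and Hadamard's inequality on $J^1$, now give
\[
\Lambda\le\sum v_N(y_i)\le\sum v_1(y_i)\le\Lambda.
\]
So the numbers $\mu_i=v_N(y_i)$ lie in $\Sigma$ and have sum $\Lambda$.

A monomial of degree greater than $L$ has exponent greater than $1$, by Lemma \ref{phis}(1). We may therefore truncate the $y_i$ at degree $L$. Among polynomials of degree at most $L$ vanishing at $0$, the subspaces $\{v_N\ge\mu\}$ with $\mu\in\Sigma$ decrease with $N$, so they stabilize. Choose $N$ beyond that point. Then $v_{N'}(y_i)\ge\mu_i$ for every $N'$, as required.
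\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Use the coordinates $y$ and the weights $1/m_i=\mu_i$. The maps $\chi_s=D_s^{-1}\circ y\circ\phi_s$ are $O(1/s)$ on $\BB$, each of their Taylor coefficients is at most $s^{-o(1)}$, and $|\det\chi_s'(0)|=s^{o(1)}$. Hence $\|\chi_s'(0)^{-1}\|\le s^{-o(1)}$. Fix $\eta>0$. On $B_{s^\eta}$ we have $\|\chi_s''\|\le s^{-o(1)}$: the terms of degree greater than $2+1/\eta$ contribute $O(1)$ by the Cauchy estimates, and there are finitely many others. By the inverse function theorem,
\begin{equation}\label{cover}
\chi_s(\BB)\supset B_{s^{2\eta}}\quad\text{for small }s.
\end{equation}

Let $\alpha=\ord\rho$, and let $\rho_0$ be the part of $\rho\circ y^{-1}$ of weight $\alpha$. Since $d\rho(0)\ne0$, we have $\alpha\le1$. Suppose $\alpha<1$. Choose $1<\theta<1/\alpha$ and put $t=s^\theta$. By \eqref{cover} with $2\eta<(\theta-1)/L$, for any fixed $\zeta\in\CC^n$ the point $y^{-1}(D_t\zeta)$ eventually lies in $\phi_s(\BB)$. So $\rho_0(\zeta)\le\lim st^{-\alpha}=0$. On the other hand, the psh functions
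\[
-\log\left(t^{-\alpha}\delta_D(y^{-1}(D_t\zeta)-t^\alpha e)\right)
\]
converge locally uniformly to $-\log(1-\rho_0)$ plus a constant. This limit is psh and bounded above on $\CC^n$, hence constant. That is impossible, so $\alpha=1$.

Finally, suppose $\gamma$ is a curve through $0$ in $\{\rho_0=0\}$, holomorphic near $\overline\Delta$. Then $h(\zeta)=y^{-1}(D_t\gamma(\zeta_1))$ satisfies $\rho\circ h=O(t^{1+\kappa})$ for some $\kappa>0$. Put $t=s^\theta$ with $1/(1+\kappa)<\theta<1$. Then $\rho\circ h<s$ for small $s$, so $h$ factors through $\phi_s$. By Lemma \ref{expo}, each Taylor coefficient of $s^{\theta\mu_i}\gamma_i$ is at most $s^{\mu_i-o(1)}$. Hence $\gamma=0$, a contradiction. This proves \eqref{hext}.
\end{proof}

\subsection{Scaling Sequence}
Let $m_1\le\dots\le m_n$ be positive integers. Let $G_m$ be the group of polynomial maps $g$ with $g(0)=0$ such that every monomial of $g_i-z_i$ has weight less than $1/m_i$. It is a finite-dimensional group of triangular automorphisms, and $\partial g/\partial z_1\equiv e$ for $g\in G_m$.

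\begin{lemma}\label{desc}
Let $\rho=\rho_0+Q$ be a real polynomial. Suppose that $\rho_0$ is homogeneous of weight $1$, that $\{\rho_0=0\}$ contains no curve through $0$, and that all monomials of $Q$ have weight less than $1$.

(1) The set $\{\rho=0\}$ contains no curve.

(2) Suppose $\rho$ has order at least $1$ with respect to some coordinates $y$ centred at $0$ and some $m'$ that is lexicographically at least $m$. Then $\ord(\rho\circ g)\ge1$ for some $g\in G_m$.
\end{lemma}

\begin{proof}
(1) If $\rho$ vanishes on a curve $\gamma$, its polarization $\rho(z,\bar w)$ vanishes for $z,w$ on $\gamma$. It then vanishes for $z,w$ in the Zariski closure of $\gamma$. So $\{\rho=0\}$ contains an affine algebraic curve. Parametrize a branch at infinity by a map $z(\zeta)$ with a pole at $0$, and let $\kappa>0$ be the largest of the products of $m_i$ with the pole order of $z_i$. As $\lambda\to0^+$,
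\[
D_{\lambda^\kappa}z(\lambda\zeta)\to(a_i\zeta^{-\kappa/m_i})_i,
\]
where $a\ne0$, and $\kappa/m_i$ is an integer if $a_i\neq0$. Since $\lambda^\kappa\rho(z(\lambda\zeta))=0$, the limit lies in $\{\rho_0=0\}$. Replacing $\zeta$ by $1/\zeta$ gives a curve through $0$, a contradiction.

(2) Let $v$ be the order defined by $y$ and $m'$. We show by induction on $n$ that $m'=m$, and that there are polynomials
\[
h_i=z_i+r_i(z_{i+1},\dots,z_n),\qquad v(h_i)\ge1/m_i,
\]
all of whose monomials have weight at most $1/m_i$.

Put $d=m_1$, and let $k$ be the number of indices with $m_i=d$. The restriction $R$ of $\rho_0$ to $\CC^k\times\{0\}$ is homogeneous of degree $d$. Differentiate $\rho$ exactly $d-1$ times in the variables $z_i,\bar z_i$ with $i\le k$, and keep the holomorphic terms of the result. Each derivative lowers $v$ by at most $1/m_1'\le1/d$. Taking holomorphic terms does not depend on the coordinates and does not lower $v$. So we obtain polynomials with $v\ge1/d$. Each is a linear form in $z_1,\dots,z_k$, coming from $R$, plus a polynomial in $z''=(z_{k+1},\dots,z_n)$ whose monomials have weight at most $1/d$.

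These linear forms span the dual of $\CC^k$. Otherwise $\sum X_i\,\partial R/\partial z_i\equiv0$ for some $X\ne0$, and the real function $R$ would vanish on $\CC X$. Taking linear combinations, we get $h_i=z_i+r_i(z'')$ with $v(h_i)\ge1/d$ for $i\le k$. Their differentials are independent, so $m_k'\le d$. Hence $m'_1=\dots=m_k'=d$, and $(m'_{k+1},\dots,m_n')$ is lexicographically at least $(m_{k+1},\dots,m_n)$. In particular $m_i'>d$ for $i>k$. Thus $(h_1,\dots,h_k,y_{k+1},\dots,y_n)$ are coordinates, and by Lemma \ref{coord}(1) we may assume $y_i=h_i$ for $i\le k$.

If $k<n$, restrict to $S=\{y_1=\dots=y_k=0\}$. In the coordinates $z''$, the restriction of $\rho$ is $\rho(-r(z''),z'')$. Its monomials have weight at most $1$. Its part of weight $1$ is $\rho_0(-r^0(z''),z'')$, where $r^0$ is the part of $r$ of weight $1/d$, and this vanishes on no curve through $0$. The induction hypothesis gives $m'=m$ and the remaining $h_i(z'')$, of order at least $1/m_i$ on $S$. As $y_1,\dots,y_k$ have larger weight, $v(h_i)\ge1/m_i$. This completes the induction.

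By Lemma \ref{coord}(1), $\ord(\rho\circ h^{-1})\ge1$. Let $h_i^0$ be the part of $h_i$ of weight $1/m_i$. Then $g=h^{-1}\circ h^0$ belongs to $G_m$, and $\ord(\rho\circ g)\ge1$.
\end{proof}

\begin{proposition}\label{scal}
A stably h-extendible, smoothly bounded pseudoconvex domain of finite type is scalable.
\end{proposition}

\begin{proof}
Let $p_j,p,t_j,\nu$ be given. We may assume that $\nu=e$ and that $\rho$ is normalized on a bounded neighbourhood $U$ of $p$. We pass to subsequences freely.

A \emph{stage} consists of numbers $\tau_j>0$ with $t_j/\tau_j\to0$, a neighbourhood $W$ of $0$, and polynomial automorphisms $\Psi_j$ such that
\[
\Psi_j(0)=p_j,\qquad\partial\Psi_j/\partial z_1\equiv\tau_je,\qquad\Psi_j(W)\subset U,
\]
and such that $\rho_j=\tau_j^{-1}\rho\circ\Psi_j$ converges in $C^\infty(W)$ to a limit $\rho_\infty$ of finite type at $0$. The translations $z\mapsto z+p_j$, with $\tau_j=1$, form a first stage. By hypothesis the limit of any stage is h-extendible, with some multitype $m$. By Lemma \ref{coord}(3) we may assume that it satisfies \eqref{hext}. We shall either finish the proof or find a stage with lexicographically smaller $m$. This suffices, since the entries of $m$ are positive integers.

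For a smooth germ $u$, put $\ell(u)=\max|c|^{1/(1-w)}$, where $c$ runs over the Taylor coefficients of the monomials of weight $w<1$. Then
\[
\ell(\sigma^{-1}u\circ D_\sigma)=\sigma^{-1}\ell(u).
\]
Let $g_j$ minimize $\ell(\rho_j\circ g)$ over a fixed compact neighbourhood of the identity in $G_m$, and let $\ell_j$ be the minimum. Then $\ell_j\le\ell(\rho_j)\to0$. Any limit point $g$ of $(g_j)$ satisfies $\ord(\rho_\infty\circ g)\ge1$, so it is the identity by Lemma \ref{coord}(2). Thus $g_j\to\mathrm{id}$.

We may assume that $\ell_j\tau_j/t_j$ is either bounded or tends to infinity. Put $\sigma_j=t_j/\tau_j$ in the first case and $\sigma_j=\ell_j$ in the second, and set
\[
\Psi_j'=\Psi_j\circ g_j\circ D_{\sigma_j},\qquad\tau_j'=\sigma_j\tau_j,\qquad\rho_j'=\sigma_j^{-1}\rho_j\circ g_j\circ D_{\sigma_j}.
\]
Since $\sigma_j\to0$ and the $\Psi_j$ are uniformly bounded on $W$, we have $\Psi_j'\to p$ locally uniformly. Since $\ell(\rho_j')$ is bounded, Taylor's formula shows that a subsequence of $(\rho_j')$ converges in $C^\infty_{\rm loc}(\CC^n)$ to a polynomial $\rho_0+Q$ as in Lemma \ref{desc}. It has the form $\re(\beta z_1)+P(z_2,\dots,z_n)$, and its zero set is of finite type by Lemma \ref{desc}(1). In the first case $\tau_j'=t_j$, and we are done.

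In the second case we have a new stage. For fixed $g\in G_m$, the maps $g_jD_{\sigma_j}gD_{\sigma_j}^{-1}\in G_m$ tend to the identity. So the minimality of $\ell_j$ gives $\ell(\rho_j'\circ g)\ge1$ for large $j$. Therefore
\begin{equation}\label{nonrem}
\ord((\rho_0+Q)\circ g)<1\quad\text{for all }g\in G_m.
\end{equation}
By Lemma \ref{desc}(2), the multitype of the new stage is lexicographically smaller than $m$.
\end{proof}

\section{Geometry of scalable domains}\label{sec4}
In this section $\Omega$ is smoothly bounded, pseudoconvex and scalable.

\subsection{Uniform Charts}
Choose finitely many \emph{patches} $(U,\nu,\rho,\Gamma)$ as follows. The function $\rho$ defines $\Omega$ in the open set $U$, with $\rho(z+\tau\nu)=\rho(z)+\tau$ and $-\rho\approx\delta$ on $\Omega\cap U$. The sets $\Gamma\subset U\cap\partial\Omega$ are compact, and their relative interiors cover $\partial\Omega$. Every point of $\Omega$ close to the boundary is $p-s\nu$ for some patch, with $p\in\Gamma$ and $s\approx\delta$.

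\begin{lemma}\label{unif}
There is $A\ge2$ with the following property. For each patch, $p\in\Gamma$ and $0<t<1/A$, there are a polynomial automorphism $\Psi$ and a continuous psh function $b=b_{p,t}:\Omega\to[0,1]$ such that:

(1) $\Psi(0)=p$, $\partial\Psi/\partial z_1\equiv t\nu$, $\Psi(\BB)\subset U$, and $t^{-1}\rho\circ\Psi$ is $A$-Lipschitz on $\BB$.

(2) $K_\Omega(\Psi,\Psi'X)\ge|X|$ and $b\circ\Psi>0$ on $B_{1/A}\cap\Psi^{-1}(\Omega)$.

(3) $b=0$ outside $\Psi(B_{1/2})$, and $b\circ\Psi-|\zeta|^2/4$ is psh where $b\circ\Psi>0$.

(4) $K_\Omega(p-s\nu,X)\ge2K_\Omega(p-t\nu,X)$ for $0<s\le t/A$.
\end{lemma}

\begin{proof}
Otherwise the statement fails for $A=j$ at some $(p_j,t_j)$, which we may take in one patch. Choose $\Psi_j$ as in Definition \ref{def:scal}, and put $\Omega_j=\Psi_j^{-1}(\Omega)$. By the convergence and Lemma \ref{attr}, (1)--(3) hold with a fixed $A$ for large $j$. A fixed ball about $-e$ lies in $\Omega_j$, so $K_{\Omega_j}(-e,X)\le C|X|$. By Lemma \ref{attr}(2), $K_{\Omega_j}(z,X)\ge2C|X|$ in a fixed neighbourhood of $0$. The derivative of $\Psi_j$ is constant on the $z_1$-axis, so (4) also holds with a fixed $A$. All four statements persist when $A$ increases, a contradiction.
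\end{proof}

By (1), for each $\theta>0$,
\begin{equation}\label{upper}
K_\Omega(\Psi(\zeta),\Psi'(\zeta)X)\le C_\theta|X|\quad\text{if }|\zeta|<1/2\text{ and }\rho(\Psi(\zeta))\le-\theta t.
\end{equation}
For $a=p-s\nu$ close to the boundary, take $t=2As$ and put
\[
\phi_a(\zeta)=\Psi\Big(-\frac e{2A}+\frac\zeta{8A^2}\Big).
\]
For the remaining points put $\phi_a(\zeta)=a+\delta(a)\zeta/4$. Then $\phi_a(0)=a$ and $\phi_a(B_2)\subset\Omega$, and on $B_2$ we have
\begin{equation}\label{chart}
\delta\circ\phi_a\approx\delta(a),\qquad K_\Omega(\phi_a,\phi_a'X)\approx|X|.
\end{equation}
We call $\phi_a(\BB)$ the \emph{chart} at $a$. The constant $J_a=|\det\phi_a'|^2$ is comparable to the volume of the Kobayashi indicatrix at any point $z$ of the chart, so $J_z\approx J_a$ there. A partition of unity gives a smooth Hermitian metric $\omega\approx K_\Omega^2$.

There are $t_0,\epsilon>0$ such that
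\begin{equation}\label{contr}
K_\Omega(p-t\nu,X)\lesssim(s/t)^\epsilon K_\Omega(p-s\nu,X),\qquad p\in\Gamma,\quad0<s\le t\le t_0.
\end{equation}
Indeed, if $t/s\le A$, the two metrics are comparable by Lemma \ref{unif}(2) and \eqref{upper}, applied at the scale $2At$. The general case follows by iterating Lemma \ref{unif}(4). Taking $t=t_0$ gives $K_\Omega\gtrsim\delta^{-\epsilon}|X|$, and hence
\begin{equation}\label{small}
\|\phi_a'\|\lesssim\delta(a)^\epsilon\quad\text{on }B_2.
\end{equation}

\subsection{Weights and Interpolation}
As in \cite{Cat89}, we pass from local psh functions to holomorphic functions by $L^2$ estimates. Inequalities between forms are meant in the sense of currents. A lower bound for $\ddb u$ by a multiple of $\omega$ is preserved under locally finite maxima.

\begin{lemma}\label{weights}
(1) For each $a$ there is a continuous psh function $\lambda:\Omega\to[0,1]$ with $\ddb\lambda\gtrsim\omega$ on the chart at $a$.

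(2) Let $M,C_*>0$, and let $w:\Omega\to\mathbb R$ have oscillation at most $M$ on every chart. For $N\ge N_0(M,C_*)$ there is a continuous function $\psi$ with $\ddb\psi\ge C_*\omega$ and $|\psi-w+N\log\delta|\le C(M,N)$.
\end{lemma}

\begin{proof}
By \cite{DF} there is a continuous psh function $\sigma$ on $\Omega$ with $-\sigma\approx\delta^\eta$ for some $\eta>0$. For $k\in\mathbb Z$ put $S_k=\{|k+\log|\sigma||<C_0\}$, where $C_0\ge4$ is so large that every chart lies in some $S_k$.

For large $k$, choose $t\approx\exp(-k/\eta)$ so that every point of $\overline S_k$ has the form $p-s\nu$ with $s<t/A$. Finitely many of the sets $\{b_{p,t}>0\}$ cover $\overline S_k$. Let $\lambda_k$ be the maximum of the corresponding functions $b_{p,t}$. By Lemma \ref{unif}(3) and \eqref{upper}, $\ddb\lambda_k\gtrsim\omega$ on $S_k$. For all other $k$, let $\lambda_k$ be a fixed small multiple of $|z|^2$. This proves (1).

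Now put
\[
\varphi=\max_k\big(\sigma\exp k+k+\lambda_k\big).
\]
With $x=k+\log|\sigma|$, the $k$-th term is $-\log|\sigma|+x-\exp x+\lambda_k$. It is at least $-\log|\sigma|-2$ if $-1\le x\le0$, and at most $-\log|\sigma|-3$ if $|x|\ge4$. So at a point $z$, only the indices with $z\in S_k$ matter. Hence $\varphi=-\eta\log\delta+O(1)$ and $\ddb\varphi\gtrsim\omega$.

Choose a locally finite family of charts such that the sets $\phi_a(B_{1/4})$ cover $\Omega$. Put
\[
\tilde w(z)=\max_a\big(w(a)-16M|\phi_a^{-1}(z)|^2\big),
\]
the maximum being over the charts of the family that contain $z$. Terms with $|\phi_a^{-1}(z)|\ge1/2$ are at most $w(z)-3M$, while some term is at least $w(z)-2M$. Thus $\tilde w$ is continuous, $|\tilde w-w|\le2M$, and $\ddb\tilde w\ge-CM\omega$. Take $\psi=\tilde w+N\varphi/\eta$.
\end{proof}

\begin{lemma}\label{interp}
There is $C_*>0$ with the following property. Let $\psi$ be continuous and psh on $\Omega$. Suppose that, on the chart at $a$, it has oscillation at most $M$ and $\ddb\psi\ge C_*\omega$. Then for each holomorphic polynomial $P$ of degree at most $2$, with coefficients bounded by $1$, there is a holomorphic function $f$ on $\Omega$ such that
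\[
f\circ\phi_a=P+O(|\zeta|^3),\qquad\int_\Omega|f|^2\exp(-\psi)\le C(M)J_a\exp(-\psi(a)).
\]
\end{lemma}

\begin{proof}
Write $\zeta=\phi_a^{-1}(z)$, and let $\chi(\zeta)$ be a cut-off function supported in $\BB$ and equal to $1$ near $0$. If $C_*$ is large, $\psi_1=\psi+(2n+4)\chi\log|\zeta|$ is psh, and $\ddb\psi_1\ge\omega$ on the chart. H\"ormander's theorem, in the form given in the appendix of \cite{Bl}, yields $u$ with
\[
\bar\partial u=P\bar\partial\chi,\qquad\int|u|^2\exp(-\psi_1)\le\int|P\bar\partial\chi|_\omega^2\exp(-\psi_1).
\]
The weight forces $u$ to vanish to third order at $a$. Take $f=\chi P-u$.
\end{proof}

Suppose $w$ has oscillation at most $M$ on every chart. Apply Lemma \ref{weights}(2) to $w(z)+\log J_z$, with $N$ large, and let $\mathcal H$ be the Bergman space with weight $\exp(-\psi)$. The mean value inequality in the charts gives
\begin{equation}\label{eval}
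|f(z)|^2\lesssim\delta(z)^{-N}\exp(w(z))\|f\|^2,\qquad f\in\mathcal H.
\end{equation}
The function in Lemma \ref{interp} satisfies
\begin{equation}\label{norm}
\|f\|^2\lesssim\delta(a)^N\exp(-w(a)).
\end{equation}
The constants depend only on $\Omega$, $M$ and $N$.

\begin{proposition}\label{metrics}
$\Omega$ satisfies (3), (4), (5) and (6) of Theorem \ref{main}.
\end{proposition}

\begin{proof}
By \eqref{chart}, the chart at $a$ contains a Kobayashi ball of fixed radius about $a$. This proves (3). It also shows that $K_\Omega$ is complete.

Apply Lemma \ref{interp} to a fixed multiple of the bounded function in Lemma \ref{weights}(1). Together with the Cauchy estimates in the chart, this gives $\kappa_\Omega(a)\approx J_a^{-1}$ and $B_\Omega(a,\phi_a'(0)X)\approx|X|$. This proves (6).

For (4) and (5) we may assume that $a$ is close to the boundary. It suffices to find a holomorphic map $F:\Omega\to\CC^n$, bounded independently of $a$, with $\|(F\circ\phi_a)'(0)-I\|\le1/2$. Take a patch for $a$. There is a fixed $r>0$ such that, for $z\in\overline\Omega$ with $|z-a|\le2r$ and for small $s>0$, we have $z-s\nu\in\Omega$ and $\delta(z-s\nu)\gtrsim s$. By \eqref{chart} and \eqref{small}, the function
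\[
w(z)=(2n+4)\min\{1,2|z-a|/r\}\log\delta(z)
\]
has bounded oscillation on the charts, uniformly in $a$. Fix a large $N\ge2n+4$. By \eqref{eval} and \eqref{norm} there is a holomorphic map $f:\Omega\to\CC^n$ with
\[
(f\circ\phi_a)'(0)=I,\qquad|f(z)|^2\lesssim(\delta(a)/\delta(z))^N\exp(w(z)).
\]
Put $s=\theta\delta(a)$ and $f_s(z)=f(z-s\nu)$. The Cauchy estimates give $|f_s-f|\le C\theta$ on the chart at $a$. Fix $\theta$ so small that $\|(f_s\circ\phi_a)'(0)-I\|\le1/4$. The map $f_s$ is uniformly bounded on $\overline\Omega\cap\{|z-a|\le2r\}$. Where $|z-a|\ge r/2$ and $\delta(z)\gtrsim s$, we have $|f(z)|\lesssim s^{n+2}$. So the $C^{n+1}$ norm of $f_s$ on $\overline\Omega\cap\{r\le|z-a|\le2r\}$ is $O(s)$.

Let $\chi$ be a translate of a fixed cut-off function, equal to $1$ for $|z-a|\le r$ and supported in $|z-a|<2r$. By Kohn's theorem \cite{Ko}, on a smoothly bounded pseudoconvex domain the equation $\bar\partial u=\alpha$, with $\bar\partial\alpha=0$, has a solution with $\|u\|_{W^{n+1}}\lesssim\|\alpha\|_{W^{n+1}}$. Take $\alpha=f_s\bar\partial\chi$. The Sobolev embedding gives $\sup|u|=O(s)$, so $F=\chi f_s-u$ is as required.
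\end{proof}

\subsection{Negative Curvature}
\begin{proposition}\label{curv}
$\Omega$ has a complete K\"ahler metric with pinched negative holomorphic bisectional curvature.
\end{proposition}

\begin{proof}
Take $\mathcal H$ with $w=0$, and let $E(z)\in\mathcal H^*$ be evaluation at $z$. The map $E$ is holomorphic. By \eqref{eval} and the Cauchy estimates in the charts,
\[
\|E(z)\|\lesssim\delta(z)^{-N/2},\qquad\|E'(z)X\|\lesssim\delta(z)^{-N/2}K_\Omega(z,X).
\]
For the $k$-th patch, put $V_k=\{p-\tau\nu:p\in\operatorname{int}\Gamma,\ |\tau|<t_0/2\}$. On $V_k\cap\Omega$ define
\[
G_k(z)=\big(s^{N/2}E(z-s\nu)\big)_s\in\ell^2(\mathcal H^*),
\]
where $s$ runs over the powers of $2$ below $t_0/2$. At $z=p-\tau\nu$, the estimate \eqref{contr} gives
\begin{align}
\|G_k(z)\|^2&\lesssim\sum_s\Big(\frac s{s+\tau}\Big)^N\lesssim\log\frac1\tau,\label{G0}\\
\|G_k'(z)X\|^2&\lesssim\sum_s\Big(\frac s{s+\tau}\Big)^N\Big(\frac\tau{s+\tau}\Big)^{2\epsilon}K_\Omega(z,X)^2\lesssim K_\Omega(z,X)^2.\label{G1}
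\end{align}
Choose smooth functions $\chi_k\ge0$, compactly supported in $V_k$, with $\sum\chi_k=1$ near $\partial\Omega$. Put $\Phi=\sum\chi_k\|G_k\|^2$.

Let $a$ be close to the boundary. By \eqref{small}, its chart lies in $V_k$ whenever it meets the support of $\chi_k$. Put $\Xi=(\chi_k(a)^{1/2}G_k\circ\phi_a)_k$. By \eqref{G1}, $\Xi'$ is uniformly bounded on $\BB$. We claim that
\begin{equation}\label{jet}
\|\Xi''(0)(X,Y)+\Xi'(0)Z\|\gtrsim|X||Y|+|Z|,\qquad X,Y,Z\in\CC^n.
\end{equation}
This inequality holds for the map $\delta(a)^{N/2}E\circ\phi_a$, as one sees by evaluating on the functions of Lemma \ref{interp} and using \eqref{norm}. The map $\delta(a)^{N/2}E(\phi_a-s\nu)$ differs from it by $O(s/\delta(a))$ on $\BB$. So it satisfies the inequality too when $\theta\le s/\delta(a)<2\theta$, for a fixed small $\theta$. If $\chi_k(a)$ is largest, this map is a component of $\Xi$ up to a factor comparable to $1$. This proves \eqref{jet}.

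By the Gauss equation, the curvature of $\ddb\|\Xi\|^2$ at $0$ is
\[
R(X,\bar X,Y,\bar Y)=-\min_Z\|\Xi''(0)(X,Y)+\Xi'(0)Z\|^2\le-c|X|^2|Y|^2.
\]
By \eqref{small} and \eqref{G0}, the difference
\[
\Phi\circ\phi_a-\|\Xi\|^2=\sum_k(\chi_k\circ\phi_a-\chi_k(a))\|G_k\circ\phi_a\|^2
\]
is $O(\delta(a)^\epsilon|\log\delta(a)|)$ in $C^4(B_{1/2})$. Therefore, outside a compact set, $\ddb\Phi$ is a K\"ahler metric comparable to $K_\Omega^2$, with pinched negative bisectional curvature.

We finish as in \cite{Bak}. Let $g_1$ be the Bergman metric of a ball containing $\overline\Omega$, and put $g=\ddb\Phi+Tg_1$. On the compact set, $g/T\to g_1$ in $C^2$ as $T\to\infty$. So for a fixed large $T$, the form $g$ is positive there and has negative bisectional curvature. Outside that set $g\approx K_\Omega^2$, and the coefficients of $g$ are $C^2$ bounded at the centres of the charts, so its curvature is bounded. By the Gauss equation for the diagonal in a product, $R(X,\bar X,Y,\bar Y)$ for a sum of two metrics is at most the sum of the corresponding terms. Hence $g$ has pinched negative bisectional curvature. It is complete because $K_\Omega$ is.
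\end{proof}

\section{Proofs of the main results}\label{sec5}
\begin{proof}[Proof of Theorem \ref{main}]
$(1)\Longrightarrow(2)$ is Proposition \ref{scal}. By Propositions \ref{metrics} and \ref{curv}, (2) implies (3), (4), (5), (6) and (8). Clearly (8) implies (7).

Assume one of (3)--(7). By Proposition \ref{univ}, there is $c>0$ such that $\Omega$ has a $c$-universal map at every point. The same holds for every domain $\Psi_j^{-1}(\Omega)$. A scaling limit is pseudoconvex, since its Levi form is a limit of semipositive forms. If it is of finite type, it is h-extendible by Proposition \ref{key}. This is (1).

The last assertion follows from $s_\Omega\le\fr_\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{point}]
Take $p=0$, $\nu=e$ and $\rho$ normalized. Suppose one of the three invariants has a positive lower limit along the normal. Proposition \ref{univ}(1) gives $c$-universal maps at $-se$ for all small $s$. Proposition \ref{key}, with $\Omega_j=\Omega$, shows that $p$ is h-extendible.

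Conversely, let $p$ be h-extendible, take $\Theta$ from Lemma \ref{coord}(3), and put $\Omega_t=(\Theta\circ D_t)^{-1}(\Omega)$. Every sequence $t_j\to0$ gives the same scaling limit $\{\rho_0=0\}$, which is of finite type. By Lemma \ref{attr}, there is $r'>0$ such that $K_{\Omega_t}(z,X)\ge|X|$ on $\Omega_t\cap B_{r'}$ for all small $t$. This set contains a fixed Euclidean ball about $-r'e/2$, which in turn contains a Kobayashi ball of fixed radius. Hence $\fr_\Omega(-r'te/2)=\fr_{\Omega_t}(-r'e/2)$ is bounded below.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\Omega\subset\CC^3$ have type at most $4$. The proof of Proposition \ref{scal} only uses that the limits of the successive stages are h-extendible. We check this.

Suppose that such a limit has nonzero Levi form at $0$. It is of finite type and of Levi corank at most one, so it is h-extendible \cite{Yu,DH}. Its multitype has $m_2=2$, and $\rho_0$ contains the monomial $|z_2|^2$, since otherwise $\{\rho_0=z_3=0\}$ would contain a curve through $0$. So the next limit $\rho_0+Q$ also has nonzero Levi form.

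It remains to treat a first stage at which the Levi form vanishes. Remove the pluriharmonic terms in $(z_2,z_3)$ of degree at most $4$. Pseudoconvexity excludes a leading cubic term, so $\rho$ has order $1$ for $m=(1,4,4)$. If $\{\rho_0=0\}$ contained a curve through $0$, its leading terms would give one of the form $(a_1\zeta^4,a_2\zeta,a_3\zeta)$ with $(a_2,a_3)\ne0$. This curve has order of contact greater than $4$ with $\partial\Omega$. So the first stage is h-extendible. If there is a second stage, then $Q$ is a polynomial of degree at most $3$ in $(z_2,z_3)$, and it is not pluriharmonic by \eqref{nonrem}. By pseudoconvexity its Levi form at $0$ is nonzero, and we are in the previous case. Hence $\Omega$ is scalable.

Now let $\rho$ be the psh polynomial in the statement. The function $\rho(\lambda z)/\lambda$ has positive derivative in $\lambda>0$ when $z\ne0$, and $d\rho(0)\neq0$. It follows that $\Omega$ is a bounded domain with smooth boundary. It is strongly pseudoconvex away from $0$, because of the term $|z|^8$. At $0$ it satisfies \eqref{hext} with $m=(1,6,6)$ and $\rho_0=\re z_1+|z_2|^6+|z_3|^6$, and its type is $6$. For small $t>0$ there is a boundary point $p_t=(it+O(t^8),0,0)$, and
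\[
t^{-6}\rho\big(p_t+(t^6\zeta_1,t\zeta_2,t\zeta_3)\big)\longrightarrow\re\zeta_1+|\zeta_2\zeta_3|^2+|\zeta_2|^6+|\zeta_3|^6.
\]
The limit is Herbort's hypersurface \cite{He83}. It has type $6$ and multitype $(1,4,4)$, and its model $\{\re\zeta_1+|\zeta_2\zeta_3|^2=0\}$ contains the $\zeta_2$-axis. So it is not h-extendible, and all the conditions of Theorem \ref{main} fail.
\end{proof}

\end{document}
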